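\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Lbb{\mathbb L}
\def\SH{\mathbb{SH}}
\def\Ac{\mathcal A}
\def\Dc{\mathcal D}
\def\Ec{\mathcal E}
\def\Fc{\mathcal F}
\def\Gc{\mathcal G}
\def\Hc{\mathcal H}
\def\Qc{\mathcal Q}
\def\Tc{\mathcal T}
\def\Wc{\mathcal W}
\def\Ad{\operatorname{Ad}}
\def\sh{\operatorname{sh}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Sym{\mathrm{Sym}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ha}[1]{\left\langle#1\right\rangle}

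\begin{document}

\title[Ruijsenaars wavefunctions and the modular group]{Ruijsenaars wavefunctions as modular group matrix coefficients in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ we construct a unitary representation of $SL(2,\Z)$ on $L^2(\R^n)$ by quantum cluster transformations. We prove that the matrix coefficients of the element $S$ between $\mathfrak{gl}_n$ Whittaker functions are the Halln\"as--Ruijsenaars eigenfunctions of the $n$-particle hyperbolic Ruijsenaars system. The case $n=2$ is due to Di Francesco, Kedem, Khoroshkin, Schrader and Shapiro. Our seeds come from the order $n$ Delaunay mosaics of a planar lattice. We also obtain an $SL(2,\Z)$-equivariant cluster realization of the $GL(n)$ spherical DAHA, and a Gaussian integral identity for the eigenfunctions with its exact constant.
\end{abstract}

\maketitle

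\section{Introduction}

This article identifies the eigenfunctions of the hyperbolic Ruijsenaars system, for any number $n$ of particles, with matrix coefficients of a cluster representation of the modular group.

The eigenfunctions $\Phi^\tau_\mu(\la)$ were constructed by Halln\"as and Ruijsenaars \cite{HR} as integrals of dimension $n(n-1)/2$. Their bispectral duality was proved in \cite{BDKK}. Belousov and Khoroshkin \cite{BK} showed that for real $\tau$ they define a unitary transform $\Fc$ with respect to the Sklyanin measure $m(\la)d\la$. The same measure is the spectral measure of the $q$-difference open Toda chain, whose eigenfunctions are the Whittaker functions $\Psi_\la(x)$, see \cite{SS18}.

For $n=2$ the two systems were linked by Di Francesco, Kedem, Khoroshkin, Schrader and Shapiro \cite{DKKSS}. Quantum Teichm\"uller theory of the punctured torus provides unitary operators $I_S$ and $I_{\sigma_+}$ representing
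$$
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \sigma_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},
$$
and their main result is the formula
\begin{equation}\label{intro}
\Phi^\tau_\mu(\la)=\ha{\Psi_\la,I_S\Psi_\mu}.
\end{equation}

In Theorem~\ref{main} we prove \eqref{intro} for all $n\ge2$, all $b>0$ and all real $\tau$. Here $I$ is a unitary representation of $SL(2,\Z)$ on $L^2(\R^n)$ in which every element acts by finitely many quantum dilogarithms followed by a metaplectic operator. The relation $(S\sigma_+)^3=S^2$ becomes the following identity between kernels of unitary operators:
\begin{equation}\label{gauss}
\int_{\R^n}\Phi^\tau_\nu(\la)\,e^{\pi i\,\nu\cdot\nu}\,\Phi^\tau_\mu(\nu)\,m(\nu)d\nu
=C_n\,e^{-\pi i(\la\cdot\la+\mu\cdot\mu)}\,\Phi^\tau_\mu(\la),
\end{equation}
where, with $c_b=i(b+b^{-1})/2$,
\begin{equation}\label{Cn}
C_n=\exp\Big(\frac{\pi i n}{4}+\frac{\pi i\,n(n-1)}{4}\,(4\tau^2-c_b^2)\Big).
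\end{equation}
This is a non-compact form of Cherednik's difference Macdonald--Mehta identity \cite{Che97}. In the physics literature it appears as a relation between duality walls, obtained in \cite{BHPS,CHMPS} as a limit of an elliptic identity of Rains \cite{Rai}.

The algebraic input is an $SL(2,\Z)$-equivariant embedding of the $GL(n)$ spherical double affine Hecke algebra (DAHA) into a quantum cluster algebra, Theorem~\ref{daha}. Such an embedding has been announced by Di Francesco, Kedem, Schrader and Shapiro, see \cite{Sha} and \cite[Section 4.3]{DKKSS}. The plan of deriving it from the Whittaker transform is theirs. We know of no written proof for $n>2$. The cluster structures on Coulomb branches in \cite{SS19} are for quivers without loops, which excludes this case, and the recent paper \cite{GL} treats $GL(2)$.

The difficulty for $n>2$ is to find a sequence of mutations representing $S$ and to compute its effect. We replace triangulations of the punctured torus by the order $n$ Delaunay mosaics of $\Z^2$, whose vertices are the $n$-element subsets cut out by discs. When the Euclidean metric varies, the mosaic changes by local moves, and these give mutations. The mosaics and their flips are known in discrete geometry \cite{Aur,EO,EGGHS}, and the passage to quivers is modelled on plabic graphs and dimers \cite{OPS,GK}. We do not compute the image of the Toda Hamiltonian step by step. Instead we bound its Newton polytope by the projection of an order polytope, and this bound suffices to identify it with the Macdonald operator.

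\section{Ruijsenaars and open Toda integrable systems}

We fix $b>0$ and $\tau\in\R$, and put
\begin{gather*}
\omega=\tfrac12(b+b^{-1}),\qquad c_b=i\omega,\qquad g=\omega-2i\tau,\qquad g^*=\omega+2i\tau,\\
q=e^{\pi ib^2},\qquad \kappa=e^{\pi bc_b},\qquad z=e^{2\pi b\tau},\qquad t=\kappa z.
\end{gather*}
Thus $\kappa^2=-q$. The sum of the coordinates of a vector $\la$ is written $\ul\la$, and $\la'$ is $\la$ without its last coordinate. The special functions $\varphi$, $S_2$ and $K_g$ are recalled in the Appendix.

\subsection{Ruijsenaars system}
Let $\La_j=e^{2\pi b\la_j}$, and let $T_j$ be the shift $\la_j\mapsto\la_j+ib$, which multiplies $\La_j$ by $q^2$. Write $e_r$ for the $r$-th elementary symmetric function. The Macdonald operators are
$$
M_r=\sum_{|J|=r}\ \prod_{j\in J,\,k\notin J}\frac{t\La_j-t^{-1}\La_k}{\La_j-\La_k}\ \prod_{j\in J}T_j,\qquad 1\le r\le n.
$$
Let $\Hc_n=L^2_{\rm sym}(\R^n,m(\la)d\la)$, where
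$$
m(\la)=\frac1{n!}\prod_{j<k}4\sh\pi b(\la_j-\la_k)\,\sh\pi b^{-1}(\la_j-\la_k).
$$
The Halln\"as--Ruijsenaars function $\Phi_\mu=\Phi_\mu^\tau$ equals $e^{-2\pi i\la\mu}$ for $n=1$. In general
\begin{equation}\label{HR}
\Phi_\mu(\la)=S_2(g)^{1-n}\int_{\R^{n-1}}e^{-2\pi i\mu_n(\ul\la-\ul\nu)}\prod_{j,k}K_g(\la_j-\nu_k)\,\Phi_{\mu'}(\nu)\,\eta(\nu)m(\nu)d\nu,
\end{equation}
where $\eta(\nu)=\prod_{j\ne k}S_2(g+i\nu_j-i\nu_k)^{-1}$ has modulus one. In the notation of \cite{BDKK,BK} this is $\Psi_\mu(-\la;g\,|\,b,b^{-1})$.

We will need the convergence of \eqref{HR} to be uniform in the parameters. Put $d(s)=\#\{\la_j<s\}-\#\{\nu_k<s\}$. Then
$$
\sum_{j,k}|\la_j-\nu_k|-\sum_{j<k}|\la_j-\la_k|-\sum_{j<k}|\nu_j-\nu_k|=\int_\R d(s)(d(s)-1)\,ds,
$$
which is at least twice the distance from any $\nu_k$ to $[\min\la_j,\max\la_j]$. By \eqref{Kbound}, the iterated integral \eqref{HR} therefore converges absolutely, and for real $\la,\mu$
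\begin{equation}\label{Phibound}
|\Phi_\mu(\la)|\le C(1+|\la|)^{n(n-1)/2}\exp\Big(-\pi\Re g\sum_{j<k}|\la_j-\la_k|\Big).
\end{equation}
This holds locally uniformly for $(b,\tau)$ in a complex neighbourhood of $\R_{>0}\times\R$, so $\Phi$ is holomorphic in these parameters.

\begin{theorem}[\cite{HR,BDKK,BK}]\label{known}
Let $\mu\in\R^n$.
\begin{enumerate}
\item The function $\Phi_\mu(\la)$ is symmetric in $\la$ and in $\mu$, and $\Phi^\tau_\mu(\la)=\Phi^{-\tau}_\la(\mu)$. It is analytic for $|\Im\la_j|<\omega/2$, with at most exponential growth on closed substrips.
\item If $b<1$, then $M_r\Phi_\mu=e_r(e^{2\pi b\mu_1},\dots,e^{2\pi b\mu_n})\Phi_\mu$.
\item For $s\in\R$, the function $\Phi_\mu$ is an eigenfunction, with eigenvalue $\prod_jK_{g^*}(s-\mu_j)$, of the operator
$$
(\Qc(s)f)(\la)=S_2(g)^{-n}\int_{\R^n}e^{-2\pi is(\ul\la-\ul\nu)}\prod_{j,k}K_g(\la_j-\nu_k)\,f(\nu)\,\eta(\nu)m(\nu)d\nu.
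$$
\item The transform $(\Fc f)(\la)=\int\Phi_\mu(\la)f(\mu)m(\mu)d\mu$ extends to a unitary operator on $\Hc_n$.
\end{enumerate}
\end{theorem}

It is clear from \eqref{HR} that $\Phi_{-\mu}(-\la)=\Phi_\mu(\la)$ and $\overline{\Phi^\tau_\mu(\la)}=\Phi^{-\tau}_\mu(-\la)$. Together with (1) and (4) this gives $\Fc^2=\Pi$, where $(\Pi f)(\la)=f(-\la)$.

\subsection{Open Toda chain}
Let $p_j=\frac1{2\pi i}\partial/\partial x_j$, and write $Y_v=e^{2\pi bv}$ for any real linear combination $v$ of the $x_j$, the $p_j$ and $\tau$. These operators preserve the dense subspace $\Dc\subset L^2(\R^n)$ spanned by the Gaussians $e^{-x\cdot Ax+\beta\cdot x}$ with $\Re A>0$ and $\beta\in\mathbb C^n$. The Toda Hamiltonians are
$$
H_r=\sum_{|J|=r}\ \prod_{j\in J}Y_{p_j}\prod_{\substack{j\in J,\ j>1\\ j-1\notin J}}\big(1+qY_{x_j-x_{j-1}}\big),
$$
and the Dehn twist operator is
$$
\mathsf T=e^{\pi i(p_1^2+\dots+p_n^2)}\prod_{r=1}^{n-1}\varphi(x_{r+1}-x_r).
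$$
Put $E(s)=1/\varphi(s-c_b/2)$ and $\zeta=e^{\pi i(1-4c_b^2)/12}$. The Whittaker function equals $e^{2\pi i\la x}$ for $n=1$. In general it is given by the Givental-type formula of \cite{SS18}, which after a shift of contours reads
\begin{equation}\label{giv}
\Psi_\la(x)=\zeta^{1-n}\int_{\R^{n-1}}e^{2\pi i\la_n(\ul x-\ul s)}\prod_{j=1}^{n-1}E(s_j-x_j)E(x_{j+1}-s_j)\prod_{j=1}^{n-2}\varphi(s_{j+1}-s_j)\,\Psi_{\la'}(s)\,ds.
\end{equation}
In particular $\Psi_\la(x^*)=\Psi_{-\la}(x)$, where $x^*=(-x_n,\dots,-x_1)$.

\begin{theorem}[\cite{SS18}]\label{whit}
The function $\Psi_\la$ is symmetric in $\la$, and $(\Wc f)(\la)=\int f(x)\overline{\Psi_\la(x)}dx$ defines a unitary map $\Wc\colon L^2(\R^n)\to\Hc_n$. One has $\Wc H_r=e_r(\La)\Wc$ on $\Dc$, and $\Wc\mathsf T=\gamma\Wc$ with $\gamma=e^{\pi i\,\la\cdot\la}$.
\end{theorem}

Define the dual Toda operator
$$
\check H=\sum_{i=1}^n\prod_{j\ne i}\frac{\La_j}{\La_j-\La_i}\,T_i.
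$$
The dual equations in the next lemma are known, see \cite[Section 2.2]{DKKSS} and the reference given there. We include a proof to fix the constants.

\begin{lemma}\label{West}
Let $f\in\Dc$.
\begin{enumerate}
\item For real $\la$, the function $\Wc f(\la)$ is holomorphic in $b$ near $\R_{>0}$. It decays faster than any exponential in $\la$, locally uniformly in $b$.
\item There is a constant $c>0$, depending only on $n$, such that $\Wc f$ is analytic and has the same decay in the strip $|\Im\la_j|\le c\,\omega$. For small $b$,
$$
\kappa^{n-1}\Wc Y_{x_1}f=\check H\Wc f,\qquad \kappa^{n-1}\Wc Y_{-x_n}f=\Pi\check H\Pi\,\Wc f.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|E(s)|\le C\min(1,e^{-\pi s\Re\omega})$, and $\varphi$ is bounded on $\R$. In the iterated integral \eqref{giv}, each variable is tied from above and from below to coordinates of $x$ by chains of factors $E$. So the product of these factors is $O(e^{-\pi d\Re\omega})$, where $d$ is the largest distance from an integration variable to $[-|x|,|x|]$. Hence the holomorphic continuation $\Psi^\vee_\la(x)$ of $\overline{\Psi_\la(x)}$ is bounded by $Ce^{C|x|}$ in both settings, and $\Wc f$ is analytic and bounded. The same holds for its product with any symmetric Laurent polynomial in $\La$, because the relations $\Wc H_r=e_r\Wc$ continue analytically. This gives the decay.

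We prove $\check H\Psi^\vee=\kappa^{n-1}Y_{x_1}\Psi^\vee$ by induction on $n$. The case $n=1$ is clear. Let $\check H^{(k)}$ be the dual Toda operator in the variables other than $\la_k$. By \eqref{func}, the shift $x_1\mapsto x_1+ib$ multiplies the integrand for $\Psi^\vee$ by $\La_n(1-\kappa^{-1}e^{2\pi b(s_1-x_1)})$. For small $b$ all the integrals involved converge, and the inductive hypothesis gives
$$
\Psi^\vee_\la(x_1+ib,x_2,\dots,x_n)=\La_k\big(1-\kappa^{1-n}Y_{-x_1}\check H^{(k)}\big)\Psi^\vee_\la(x)
$$
for $k=n$. By symmetry in $\la$ this also holds for $k=n-1$. Subtract the two equations and use
$$
\La_n\check H^{(n)}-\La_{n-1}\check H^{(n-1)}=(\La_n-\La_{n-1})\check H.
$$
The formula for $Y_{-x_n}$ follows on replacing $x$ by $x^*$.
\end{proof}

\subsection{Spherical double affine Hecke algebra}\label{sdaha}
In algebraic statements $\kappa$ and $z$ are indeterminates, and $\Bbbk=\Q(\kappa,z)$. The spherical DAHA $\SH$ of $GL(n)$ acts faithfully on the ring $\Sym$ of symmetric Laurent polynomials in $\La$ over $\Bbbk$, and we identify it with its image. We use the following facts from \cite{Che05,SV,BS}.

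The algebra $\SH$ contains all the $e_r(\La)$ and $M_r$. It is generated by the four operators
$$
E_{(1,0)}=e_1(\La),\qquad E_{(0,1)}=M_1,\qquad E_{(-1,0)}=\Pi E_{(1,0)}\Pi,\qquad E_{(0,-1)}=\Pi E_{(0,1)}\Pi.
$$
The group $SL(2,\Z)$ acts on $\SH$ by automorphisms. The elements $\sigma_+$ and $S^2$ act as conjugation by $\gamma$ and $\Pi$ respectively, and $S$ sends $e_r(\La)$ to $M_r$.

\subsection{Strategy}
Section~\ref{sec3} collects what we need about mutations. In Section~\ref{sec4} we attach cluster transformations to the elements of $SL(2,\Z)$ and show that they induce the above action on $\SH$. In Section~\ref{sec5} we deduce, for small $b$, that the operator attached to $S$ is a multiple of $\Wc^*\Fc\Wc$. Analytic continuation removes the restriction on $b$. The group relations then follow, and the phase $C_n$ is found by sending one particle to infinity.

\section{Quantum cluster transformations}\label{sec3}

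We use the formalism of \cite{FG}, keeping all seeds inside one lattice. Let $N$ be the lattice with basis $x_j,p_j,\tau$ and skew form $(v,v')=2\pi i[v,v']$. Thus $(p_j,x_k)=\delta_{jk}$, and $\tau$ spans the kernel. The quantum torus $\Tc$ has basis $Y_v$, $v\in N$, over $\Z[\kappa^{\pm1}]$, with
$$
q^{(v,v')}Y_vY_{v'}=Y_{v+v'},\qquad Y_\tau=z.
$$
For $y\in N$, conjugation by $\varphi(y)$ defines an automorphism $\Ad_y$ of the fraction field of $\Tc$. If $(v,y)=d$, then
\begin{equation}\label{Ad}
\Ad_yY_v=\begin{cases}Y_v\prod_{k=1}^d(1+q^{2k-1}Y_y)^{-1},&d\ge0,\\[2pt] Y_v\prod_{k=1}^{-d}(1+q^{1-2k}Y_y),&d\le0.\end{cases}
\end{equation}

We say that $A\in\Tc$ is \emph{Laurent at $y$} if $\Ad_yA\in\Tc$. Equivalently, the part of $A$ supported on any coset $v+\Z y$ with $d>0$ is divisible on the right by $\prod_{k=1}^d(1+q^{2k-1}Y_y)$. For such $A$, formula \eqref{Ad} has the following consequence.
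\begin{itemize}
\item[$(*)$] Suppose the part of $A$ on a coset has extreme exponents $v_-$ and $v_+\in v_-+\Z_{\ge0}y$. Then the part of $\Ad_yA$ on that coset has extreme exponents $v_-$ and $v_+-dy$, in this order, with the same two coefficients.
\end{itemize}

Call $A\ne0$ \emph{monic} if its coefficient at every vertex of its Newton polytope is $1$. If $A$ is monic and Laurent at $y$, then $\Ad_yA$ is monic. Indeed, let $\xi$ be a generic linear functional. By $(*)$, the $\xi$-leading coefficient of $\Ad_yA$ is the leading coefficient of $A$ with respect to $\xi$ if $\xi(y)<0$, and with respect to $v\mapsto\xi(v-(v,y)y)$ if $\xi(y)>0$.

A \emph{seed} is a linearly independent family $\mathbf y=(y_k)$ in $N$. Its mutation at $k$ is the seed
$$
y'_k=-y_k,\qquad y'_j=y_j+\max\{(y_k,y_j),0\}\,y_k\quad(j\ne k).
$$
Let $\Lbb(\mathbf y)$ be the algebra of elements that are Laurent at every $y_k$. The quantum Laurent phenomenon takes the following form, valid for any lattice with an integral skew form.

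\begin{theorem}[{\cite[Theorem 5.1]{BZ}}]\label{laurent}
If $\mathbf y'$ is the mutation of $\mathbf y$ at $k$, then $\Ad_{y_k}\Lbb(\mathbf y)=\Lbb(\mathbf y')$.
\end{theorem}

To match the setting of \cite{BZ}, one enlarges the lattice by vectors dual to the $y_k$. The algebra $\Lbb(\mathbf y)$ then becomes their upper bound.

A \emph{cluster transformation} of $\mathbf y$ consists of successive mutations, at vectors $y^{(1)},\dots,y^{(l)}$ say, and an isometry $\vartheta$ of $N$ that fixes $\tau$ and maps the final seed onto $\mathbf y$. It defines an automorphism $\theta$ of $\Lbb(\mathbf y)$ and a unitary operator $I$ on $L^2(\R^n)$:
\begin{equation}\label{clop}
\theta=\vartheta\circ\Ad_{y^{(l)}}\circ\dots\circ\Ad_{y^{(1)}},\qquad I=\widehat\vartheta\,\varphi(y^{(l)})\cdots\varphi(y^{(1)}).
\end{equation}
Here $\widehat\vartheta$ is the inhomogeneous metaplectic operator implementing $\vartheta$. It is unique up to a phase.

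We need a precise sense in which $I$ implements $\theta$. Let $V$ be the real span of the $x_j,p_j$ with its Euclidean norm. Let $\Ec_R$ be the intersection of the domains of the self-adjoint operators $e^{2\pi v}$ with $v\in V$ and $|v|<R$.

\begin{lemma}\label{domain}
\begin{enumerate}
\item Let $f$ lie in the domains of finitely many operators $e^{2\pi v}$. Then $f$ is a limit of elements of $\Dc$ in all their graph norms simultaneously.
\item Fix a cluster transformation and $A\in\Lbb(\mathbf y)$. There is $b_0>0$ such that for $b<b_0$, $\tau\in\R$ and $f\in\Dc$ one has $I^{\pm1}f\in\Ec_1$ and
$$
IAf=\theta(A)If,\qquad I^{-1}\theta(A)f=AI^{-1}f.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Average $e^{2\pi iw}f$ over $w\in V$ against a Gaussian approximate identity. The operator $e^{2\pi v}$ commutes with $e^{2\pi iw}$ up to a scalar exponential in $w$, so the averages converge to $f$ in each graph norm. The averaging operator has a Gaussian kernel. Hence each average is an integral of elements of $\Dc$, convergent in the same norms.

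(2) Pairing with $\Dc$ shows that $e^{2\pi v}$ maps $\Ec_R$ to $\Ec_{R-|v|}$, with the usual product rule. Let $y$ be one of the $y^{(k)}$, let $v\in V$, and put $d=(v,y)$. If $d=0$, then $\varphi(y)$ commutes with $e^{2\pi v}$. Otherwise choose a Schr\"odinger model in which $y$ is a coordinate and $e^{2\pi v}$ is the shift $y\mapsto y-id$. Its domain consists of the functions analytic in the corresponding strip with bounded $L^2$ norms on horizontal lines.

If $|d|<\omega$, then $\varphi^{\pm1}$ is analytic in this strip and is $O(e^{2\pi|d\Re y|})$. So there is a constant $C$, depending only on $y$, with the following property. Whenever $CR<\omega$, the operators $\varphi(y)^{\pm1}$ map $\Ec_{CR}$ to $\Ec_R$, and
$$
e^{2\pi v}\varphi(y)f=\varphi(y-id)e^{2\pi v}f\qquad(f\in\Ec_{CR},\ |v|<R).
$$
By \eqref{func}, the relations \eqref{Ad} with denominators cleared therefore hold on these vectors when $b$ is small. All intermediate images of $A$ lie in $\Tc$ by Theorem~\ref{laurent}. There are finitely many steps, and $\omega\to\infty$ as $b\to0$, so the relations can be composed for small $b$.
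\end{proof}

\section{Delaunay mosaics and the spherical DAHA}\label{sec4}

\subsection{Seeds from a planar lattice}
Let $G$ be a positive definite quadratic form on $\R^2$, and take circles with respect to $G$. To each $n$-element set $D\subset\Z^2$ assign the point $\big(\sum_{a\in D}a,\sum_{a\in D}G(a)\big)\in\R^2\times\R$. The lower boundary of the convex hull of these points projects to a subdivision $\Sigma(G)$ of the plane, the \emph{order $n$ Delaunay mosaic} \cite{Aur,EO}.

A lower face is obtained by minimizing $\sum_{a\in D}G(a-c)$ for some $c\in\R^2$. So every cell comes from a circle. If $A$ and $B$ are the sets of lattice points inside and on the circle, with $|A|<n\le|A|+|B|$, the cell is the convex hull of the points $\sum_{a\in D}a$ with $A\subset D\subset A\cup B$. The group $\Z^2$ acts by translating the sets $D$, with finitely many orbits of cells.

Call $G$ \emph{generic} if $|B|\le3$ whenever $|A|<n$. Then $\Sigma(G)$ is a triangulation, and each vertex comes from a unique set $D$. Each edge has the form $\{C\cup a,C\cup a'\}$. A triangle has $B=\{a_1,a_2,a_3\}$, numbered counterclockwise, and its vertices are the sets $A\cup a_i$ or the sets $A\cup B\setminus a_i$. We orient its sides so that $a_i$ gets replaced by $a_{i+1}$, indices modulo $3$. This orientation is cyclic.

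For translation classes of vertices $D,D'$, put
$$
\eps(D,D')=\tfrac12\big(\#\{D\to D'\}-\#\{D'\to D\}\big),
$$
counting the sides of all triangles modulo translation. A \emph{seed for $\Sigma$} is a seed $(y_D)$, indexed by the vertex classes, with $(y_D,y_{D'})=\eps(D,D')$.

\begin{lemma}\label{moves}
Any two generic forms are joined by a path along which the mosaic changes by finitely many moves. Each move is performed on all translates of a cell with $B=\{a_1,a_2,a_3,a_4\}$, numbered counterclockwise, and is of one of two types.
\begin{enumerate}
\item[(i)] If $|A|=n-1$ or $n-3$, the diagonal of a quadrilateral is switched. The matrix $\eps$ is unchanged.
\item[(ii)] If $|A|=n-2$, write $[ij]=A\cup\{a_i,a_j\}$. The parallelogram with corners $[12],[23],[34],[14]$ is coned from the interior vertex $[13]$ before the move and from $[24]$ after it. Mutation at $[13]$ turns a seed for the old triangulation into a seed for the new one, and preserves $\sum_Dy_D$.
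\end{enumerate}
\end{lemma}

\begin{proof}
Circles with $|A|<n$ have locally bounded radius. So the nongeneric forms lie on a locally finite family of lines in the projective plane of forms. Five points on a circle determine $G$ up to scale. We may therefore choose a path that crosses these lines transversally and along which $|B|\le4$ whenever $|A|<n$.

Near a crossing, the mosaic refines the degenerate one. A cell with $|B|=4$ is subdivided according to which diagonal of $B$ is lower when $B$ is lifted to the graph of $G$. This gives the two moves. Moves at the same crossing take place in cells with disjoint interiors, and we perform them one orbit at a time.

In case (i) the diagonal receives opposite orientations from its two triangles, and the four sides keep their orientations. In case (ii), adjacent triangles orient the interior edges alike:
$$
[12]\to[13],\qquad[34]\to[13],\qquad[13]\to[23],\qquad[13]\to[14].
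$$
These arrows do not cancel modulo translation. Indeed, if $C\cup a$ and $C\cup a'$ are translates, then $C\cup\{a,a'\}$ is an arithmetic progression. But for two adjacent vertices of our cell this set contains three points of a circle.

The move reverses the four arrows. It also reverses the orientation that each side of the parallelogram receives from inside, which adds an arrow from each of $[12],[34]$ to each of $[23],[14]$. This is quiver mutation. The sum of the seed vectors is preserved because exactly two arrows leave $[13]$.
\end{proof}

Our base point is the form $G_0(j,k)=(j+\sigma k)^2+R^2k^2$, with $\sigma=\frac n2-\frac14$ and $R$ large. For $1\le r\le n-1$ put
\begin{align*}
D_r^-&=\big(\{0,\dots,r-1\}\times\{1\}\big)\cup\big(\{r,\dots,n-1\}\times\{0\}\big),\\
D_r^+&=\big(\{0,\dots,r-1\}\times\{1\}\big)\cup\big(\{r-1,\dots,n-2\}\times\{0\}\big),
\end{align*}
and let $D_0=\{0,\dots,n-1\}\times\{0\}$. The class of $D_0$ is also denoted $D_0^-$ or $D_n^-$.

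\begin{lemma}\label{base}
The form $G_0$ is generic, and the vertex classes of $\Sigma_0=\Sigma(G_0)$ are $D_0$ and the $D_r^\pm$. A seed for $\Sigma_0$ is
\begin{equation}\label{seed}
y_r^+=x_{r+1}-x_r,\qquad y_r^-=p_r-p_{r+1}+x_r-x_{r+1},\qquad y_0=p_n-p_1-2\tau.
\end{equation}
The pairs $\{D_r^+,D_r^-\}$ and $\{D_0,D_1^-\}$ are edges of $\Sigma_0$, and $D_r^+$ is adjacent to a vertex of class $D^-_{r+1}$.
\end{lemma}

\begin{proof}
Use $j+\sigma k$ as the horizontal coordinate, so that the lattice rows lie at distance $R$ from each other. A disc meeting three consecutive rows cuts a chord of length at least $2R$ on the middle one. So a circle with $|A|<n$ meets at most two rows, in chords whose midpoints are vertically aligned. Conversely, any two such chords of bounded length in adjacent rows are cut out by a circle meeting no other row. Since $2\sigma\notin\Z$, the four endpoints cannot all be lattice points, and $G_0$ is generic.

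Thus a vertex is either a string of $n$ consecutive points in one row, or a union of two strings in adjacent rows whose midpoints differ horizontally by less than $1$. The upper midpoint minus the lower one lies in $-\frac14+\Z$. The values $-\frac14$ and $\frac34$ give $D_r^-$ and $D_r^+$.

In each triangle, two points of $B$ lie in one row. The side exchanging them moves the upper string to the left or the lower string to the right. If the other string is empty, this side joins two translates of $D_0$, and the triangle contributes nothing to $\eps$. Otherwise the side is $D_r^+\to D_r^-$.

For each $r$ there are two such edges up to translation, one for each row. Each lies in two triangles, found by lengthening or shortening the chord in the other row until it meets a lattice point. In the third vertex one point has changed rows, and the midpoints differ by less than $\frac12$. So we get two copies of each of the cycles
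$$
D_r^+\to D_r^-\to D^-_{r\pm1}\to D_r^+.
$$
After cancellation the arrows are $D_r^+\rightrightarrows D_r^-$, $D_{r\pm1}^-\to D_r^+$, $D_1^-\to D_0$ and $D_{n-1}^-\to D_0$. These agree with the pairings of \eqref{seed}.

Finally, the edge $\{D_0,D_1^-\}$ comes from the circle through $(0,0)$ and $(0,1)$ whose centre has horizontal coordinate $\frac n2-\frac38$.
\end{proof}

For $n=2$, \eqref{seed} is the Markov seed of \cite{DKKSS}. We write $\Lbb$ for the algebra $\Lbb(\mathbf y)$ of \eqref{seed}. The seed vectors sum to $-2\tau$. They form a basis of $N\otimes\R$ together with $\ul p$ and $\ul x$, to which they are orthogonal. For $u\in\Z^2$ put $\ha u=(u_1\ul p+u_2\ul x)/n$.

\begin{defn}
Let $h\in SL(2,\Z)$. Choose a path from $G_0$ to $G_0\circ h$ as in Lemma~\ref{moves}. Mutating \eqref{seed} along it gives a seed $(y'_D)$ for $h^{-1}\Sigma_0$. Define $\vartheta$ by $y'_D\mapsto y_{hD}$ and $\ha u\mapsto\ha{hu}$. We say that the resulting cluster transformation, and the maps \eqref{clop}, are \emph{attached to $h$}.
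\end{defn}

The map $\vartheta$ is an isometry fixing $\tau$. To see that it preserves $N$, consider
$$
w_u=\ha u-\frac1n\sum_D\det\Big(u,\sum_{a\in D}a\Big)y_D,
$$
which is well defined modulo $\sum\Z y_D$. This class is unchanged by the moves, and $\vartheta$ sends $w_u$ to $w_{hu}$. With the above representatives in $\Sigma_0$ one finds
\begin{equation}\label{w}
w_{(1,0)}=p_n,\qquad w_{(0,1)}=x_1-(n-1)\tau.
\end{equation}
These two vectors, the $y_D$ and $\tau$ generate $N$.

By concatenating paths, we see that a product of transformations attached to $h$ and $h'$ is attached to $hh'$. We record two examples.

For $h=-1$ take the constant path. Then $\vartheta$ sends $x_j\mapsto-x_{n+1-j}$ and $p_j\mapsto-p_{n+1-j}$, and the operator is $f(x)\mapsto f(x^*)$.

For $h=\sigma_+$ increase $\sigma$ by $1$. The only mutations occur at $\sigma=n/2$, at the commuting vectors $y_r^+$. The map $\vartheta$ sends $-y_r^+\mapsto y_r^-$ and $y_r^-+2y_r^+\mapsto y_r^+$, so it is $x_j\mapsto x_j+p_j$, $p_j\mapsto p_j$. The operator is $\mathsf T$.

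\subsection{Loop elements}
Let $u\in\Z^2$ be primitive, and let $\ell$ be the line $\det(u,\cdot)=\frac12$, directed along $u$. Let $k(D)$ be the number of points of $D$ to the left of $\ell$. We say that $\ell$ \emph{splits} a set having points on both of its sides. If $\ell$ crosses an ellipse, we order the points of the ellipse counterclockwise, starting from the point where $\ell$ exits. The points to the left of $\ell$ come first.

Let $\{C\cup a,C\cup a'\}$ be an edge such that $\ell$ splits $C\cup\{a,a'\}$. The order of $a$ and $a'$ is the same on every ellipse through them that encloses $C$. Indeed, either $\ell$ separates $a$ from $a'$, or the exit point lies on the side of the chord $aa'$ on which $\ell$ meets the convex hull of $C\cup\{a,a'\}$.

\begin{defn}
Let $O_u$ be the set of functions $\chi$ from the vertices of $\Sigma$ to $[0,1]$, invariant under translation by $u$, such that:
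\begin{enumerate}
\item[(a)] $\chi(D)=k(D)/n$ whenever $k(D)\in\{0,n\}$;
\item[(b)] $\chi(C\cup a)\ge\chi(C\cup a')$ for every edge as above on which $a$ precedes $a'$.
\end{enumerate}
Given a seed for $\Sigma$, let $P_u\subset N\otimes\R$ be the image of $O_u$ under
$$
v(\chi)=\ha u+\sum_{D\bmod\Z u}\Big(\chi(D)-\frac{k(D)}n\Big)y_D.
$$
\end{defn}

The sum is finite by (a), and $P_u$ is a convex polytope. On an edge that is not split, (a) makes the two values of $\chi$ equal, so the inequality in (b) holds for either order.

\begin{lemma}\label{poly}
A move of type (i) does not change $P_u$. Consider a move of type (ii), with $y=y_{[13]}$. If $L\in\Tc$ is Laurent at $y$ and supported in $P_u$, then $\Ad_yL$ is supported in the new polytope $P'_u$.
\end{lemma}

\begin{proof}
In case (i) the sides of the quadrilateral already order its vertices totally, so the condition on either diagonal is redundant.

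In case (ii) take $\chi\in O_u$ and consider one translate of the parallelogram. Write $\chi_{ij}=\chi([ij])$. Suppose first that $\ell$ splits $A\cup B$. Up to the relabelling $i\mapsto i+2$, the order on $B$ is one of the two below. Given the values at the corners, (b) confines the interior value to the following intervals.
$$
\begin{array}{c|c|c}
\text{order}&\chi_{13}\text{ (before)}&\chi_{24}\text{ (after)}\\\hline
a_1,a_2,a_3,a_4&[\max(\chi_{23},\chi_{14}),\,\chi_{12}]&[\chi_{34},\,\min(\chi_{23},\chi_{14})]\\
a_2,a_3,a_4,a_1&[\chi_{14},\,\min(\chi_{12},\chi_{34})]&[\max(\chi_{12},\chi_{34}),\,\chi_{23}]
\end{array}
$$
All four intervals are nonempty, by (b) on the sides of the parallelogram. In both rows an interval $[\alpha,\beta]$ is replaced by
\begin{equation}\label{int}
[\chi_{12}+\chi_{34}-\beta,\ \chi_{23}+\chi_{14}-\alpha].
\end{equation}
Condition (a) for $[24]$ holds automatically. If $k([24])=0$, we are in the first row with $\chi_{23}=\chi_{34}=0$. If $k([24])=n$, we are in the second row with $\chi_{23}=\chi_{34}=1$. When $\ell$ does not split $A\cup B$, all the values coincide, and \eqref{int} holds with $\alpha=\beta$.

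Define $\chi',\chi''\in O'_u$ by giving each new vertex the upper, respectively the lower, endpoint of \eqref{int}. We have
$$
k([13])+k([24])=k([12])+k([34])=k([23])+k([14]).
$$
By the mutation rule, the images of $\chi'$ and $\chi''$ in $P'_u$ are therefore
$$
v-\sum(\chi_{13}-\alpha)\,y\qquad\text{and}\qquad v-(v,y)\,y+\sum(\beta-\chi_{13})\,y.
$$
Here $v=v(\chi)$, and the sums, which are nonnegative, run over the translates modulo $\Z u$.

Now let $v_\pm$ be as in $(*)$. Apply the first formula to $v_-$ and the second to $v_+$. By convexity, $P'_u$ contains the segment from $v_-$ to $v_+-dy$.
\end{proof}

Put $(f_1,\dots,f_{2n-2})=(y^+_{n-1},y^-_{n-1},\dots,y_1^+,y_1^-)$ and $v_k=p_n+f_1+\dots+f_k$. Then $H_1=\sum_{k=0}^{2n-2}Y_{v_k}$, and \eqref{seed} gives
\begin{equation}\label{pair}
(v_{k-1},f_k)=(v_k,f_k)=1,\qquad (v_j,f_k)\le0\ \ (j\ne k-1,k),\qquad (v_j,y_0)\le0.
\end{equation}

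\begin{prop}\label{loops}
For each primitive $u$ there is a unique monic element $L_u\in\Lbb$ supported in the polytope $P_u$ of the seed \eqref{seed}. One has $L_{(1,0)}=H_1$. If $\theta$ is attached to $h$, then $\theta(L_u)=L_{hu}$.
\end{prop}

\begin{proof}
By Lemma~\ref{poly}, the injective map $\theta$ carries monic elements of $\Lbb$ supported in $P_u$ to monic elements supported in $P_{hu}$. So it suffices to prove existence and uniqueness for $u=(1,0)$.

In this case, on an edge that changes the size of the upper string, the vertex with the longer upper string has the larger value. The remaining split edges give $\chi(D_r^+)\ge\chi(D_r^-)$. By Lemma~\ref{base}, $O_u$ is therefore the simplex
$$
0\le\chi(D_1^-)\le\chi(D_1^+)\le\chi(D_2^-)\le\dots\le\chi(D_{n-1}^+)\le1.
$$
By \eqref{w}, $v(\chi)=p_n+\sum\chi(D_r^\pm)y_r^\pm$. Hence the points of $N$ in $P_u$ are exactly the $v_k$. By \eqref{pair}, a linear combination of the $Y_{v_k}$ lies in $\Lbb$ if and only if all its coefficients are equal.
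\end{proof}

\begin{lemma}\label{supp}
In every exponent of $L_{(0,1)}$, the coefficients of the $x_j$ sum to $1$ and those of the $p_j$ sum to $0$. The coefficients of $x_n$ and $p_1$ are nonnegative, and that of $\tau$ lies in $[1-n,n-1]$.
\end{lemma}

\begin{proof}
For $u=(0,1)$, formula \eqref{w} gives
$$
v(\chi)=x_1-(n-1)\tau+\sum_{D=D_0,D_r^\pm}c(D)\,y_D,\qquad c(D)=\sum_{j=1}^{n-1}\big(\chi(D-(j,0))-1\big).
$$
This proves the claims about the two sums and about $\tau$. The coefficients of $x_n$ and $p_1$ are $c(D_{n-1}^+)-c(D_{n-1}^-)$ and $c(D_1^-)-c(D_0)$.

The edge $\{D_{n-1}^+,D_{n-1}^-\}$ exchanges two points of the bottom row. For any upward line splitting it, the left point comes first, and this point belongs to $D_{n-1}^+$. The edge $\{D_0,D_1^-\}$ exchanges two points of the leftmost column. For any upward line splitting it, the upper point comes first, and this point belongs to $D_1^-$. So both differences are sums of nonnegative terms.
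\end{proof}

\subsection{Cluster realization of the spherical DAHA}
Extend scalars to $\Bbbk$. Let $\Ac$ be the algebra of elements of $\Tc_\Bbbk$ that are Laurent at $y_1^+,\dots,y_{n-1}^+$. It contains $\Lbb$, the $H_r$, $H_n^{-1}$ and the $Y_{\pm x_j}$. The next lemma is a form of the algebraic Whittaker transform of \cite{SS25}.

\begin{lemma}\label{pi}
There is a faithful representation $\pi$ of $\Ac$ on $\Sym$ with $\pi(H_r)=e_r(\La)$ and $\pi(Y_{x_1})=\kappa^{1-n}\check H$. Under $\pi$, the involution attached above to $-1$ becomes conjugation by $\Pi$.
\end{lemma}

\begin{proof}
Let $\Tc_\Bbbk$ act on the space with basis $|\mu\rangle$, $\mu\in\Z^n$, as follows. The operator $Y_{p_j}$ raises $\mu_j$ by one, and $Y_{x_j}$ multiplies by $\kappa^{2j-n-1}q^{2\mu_j}$. Then $1+q^{2k-1}Y_{y_r^+}$ kills $|\mu\rangle$ when $\mu_{r+1}-\mu_r=-k$. Hence, for each $r$, the algebra $\Ac$ preserves the span of the $|\mu\rangle$ with $\mu_{r+1}<\mu_r$.

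The quotient by these subspaces has a basis indexed by $\mu_1\le\dots\le\mu_n$. It is faithful, as one sees by acting on vectors deep inside this cone. Identify it with $\Sym$ by
$$
|\mu\rangle\longmapsto P_{(\mu_n,\dots,\mu_1)}(\La;q^2,0)\Big/\prod_r(q^2;q^2)_{\mu_{r+1}-\mu_r},
$$
where $P$ is the Macdonald polynomial. The two formulas are then the Pieri rule and the eigenvalue equation \cite[VI, (6.24) and (4.15)]{Mac}, with Macdonald's second parameter equal to zero. The last claim holds because $\mu\mapsto\mu^*$ corresponds to $\La\mapsto\La^{-1}$.
\end{proof}

\begin{prop}\label{mac}
One has $\pi(L_{(0,1)})=M_1$.
\end{prop}

\begin{proof}
Write $L=L_{(0,1)}$.

\emph{Step 1: conjugation by the Baxter operator.} We use the mutation sequence of \cite{SS18}. Adjoin to $N$ a central vector $\upsilon$, put $U=Y_\upsilon$, and consider the seed $p_n+\upsilon,f_1,\dots,f_{2n-2}$. By Lemma~\ref{supp}, every exponent of $L$ pairs nonpositively with $p_n$. So $L$ is Laurent at all vectors of this seed. Mutate at them in order. By \eqref{pair}, the successive mutation vectors are $v_k+\upsilon$.

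Let $\psi$ be the power series with $\psi(0)=1$ and $\psi(q^{-1}X)=(1+X)\psi(qX)$, and put
$$
\mathsf B(U)=\psi(UY_{v_{2n-2}})\cdots\psi(UY_{v_0}).
$$
By Theorem~\ref{laurent}, the power series $L(U)=\mathsf B(U)L\mathsf B(U)^{-1}$ is a polynomial in $U$. We also have
$$
\mathsf B(q^{-1}U)\mathsf B(qU)^{-1}=H(U):=1+\sum_rU^rH_r.
$$
To see this, note that $H_r$ is the sum of $Y_{v_{k_1}+\dots+v_{k_r}}$ over the sets of $r$ pairwise orthogonal vectors $v_k$, and add the factors of $\mathsf B$ one at a time. A sum $v$ of pairwise orthogonal $v_j$ with $j<k$ has $(v,v_k)=0$ or $1$. With $X=UY_{v_k}$, the element $\psi(q^{-1}X)Y_v\psi(qX)^{-1}$ equals $Y_v(1+X)$ or $Y_v$ respectively.

It follows that
\begin{equation}\label{bax}
L(q^{-1}U)H(U)=H(U)L(qU).
\end{equation}
Every coefficient $L'$ of $L(U)$ has total degree one in the $x_j$, so $L'H_n=q^2H_nL'$. Comparing top coefficients in \eqref{bax} shows that $L(U)$ has degree one.

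\emph{Step 2: $\pi(L)$ is a first order operator.} The commutative ring $\Sym\otimes\Sym$ acts on operators by left and right composition. Denote its two sets of variables by $\La$ and $\tilde\La$, and put $Z=(e_1(\tilde\La)-e_1(\La))/(q^2-1)$. The linear term of \eqref{bax} gives $\pi(L(U))=(1+qUZ)\pi(L)$. So modulo the annihilator of $\pi(L)$ we have
\begin{equation}\label{ann}
(1+UZ)\prod_j(1+U\tilde\La_j)\equiv(1+q^2UZ)\prod_j(1+U\La_j),\qquad e_n(\tilde\La)\equiv q^2e_n(\La).
\end{equation}
The coefficient of $U^n$ shows that $(q^2-1)e_n(\La)$ is congruent to a multiple of $Z$, so $Z$ is invertible in the quotient ring. Setting $U=-Z^{-1}$ gives $\prod_j(Z-\La_j)\equiv0$.

Hence the functions $m_k=(Z^k\pi(L))(1)$, $k\ge0$, have the form $\sum_iA_i\La_i^k$. The rational functions $A_i$ are permuted by the symmetric group, and
$$
\mathsf N:=A_1\prod_{j>1}(\La_1-\La_j)=\sum_{k=0}^{n-1}(-1)^{n-1-k}e_{n-1-k}(\La_2,\dots,\La_n)\,m_k.
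$$
Taking logarithms in \eqref{ann} gives $\sum_j\tilde\La_j^k\equiv\sum_j\La_j^k+(q^{2k}-1)Z^k$. So for any symmetric polynomial $F$, the element $F(\tilde\La)$ is congruent to a polynomial in $Z$ whose value at $Z=\La_i$ is $T_iF$. Therefore $\pi(L)F=\sum_iA_iT_iF$. This extends to all of $\Sym$ by the second relation in \eqref{ann}.

By Lemma~\ref{supp}, $\pi(L)$ preserves degree and never lowers $\mu_1$. It thus maps polynomials to polynomials. Hence $m_k$ is a homogeneous polynomial of degree $k$, and $\mathsf N$ is a homogeneous polynomial of degree $n-1$, symmetric in $\La_2,\dots,\La_n$.

\emph{Step 3: the vertex $y_0$.} Write $f=\mathsf N/\prod_{j>1}(-\La_j)$ as $\sum_{k=0}^{n-1}a_k(\La)\La_1^k$ with $a_k\in\Sym$. Define $X_0=\kappa^{n-1}Y_{x_1}$ and $X_{k+1}=[X_k,H_1]/(q^2-1)$. Then $\pi(X_k)$ is obtained from $\check H$ by inserting $\La_i^k$ in its $i$-th term. By faithfulness,
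$$
L=\sum_k\pi^{-1}(a_k)X_k.
$$
The part of $L$ whose exponents have $x$-component exactly $x_1$ is computed by replacing each $H_r$ with $e_r(Y_{p_1},\dots,Y_{p_n})$. It equals $\kappa^{n-1}f(Y_{p_1},\dots,Y_{p_n})Y_{x_1}$.

Since $L$ is Laurent at $y_0$ and $(x_1,y_0)=1$, the function $f$ is divisible by
$$
1+q^{-1}z^{-2}\La_n/\La_1=1-t^{-2}\La_n/\La_1.
$$
By symmetry and degree, $\mathsf N=c\prod_{j>1}(t\La_1-t^{-1}\La_j)$ for some $c\in\Bbbk$. That is, $\pi(L)=cM_1$.

The part of $L$ just considered is now $cz^{1-n}\prod_{j>1}(1-t^2Y_{p_1-p_j})Y_{x_1}$. So $c$ is a Laurent polynomial in $z$, and the bound on $\tau$ in Lemma~\ref{supp} forces it to be independent of $z$. The lowest term of $M_1$ in $z$ is $t^{1-n}\check H$, so the lowest term of $L$ is the single monomial $cz^{1-n}Y_{x_1}$. Since $L$ is monic, $c=1$.
\end{proof}

\begin{theorem}\label{daha}
There is an injective homomorphism $\iota\colon\SH\to\Lbb_\Bbbk$ with $\pi\circ\iota=\mathrm{id}$. It sends $e_r(\La)$ to $H_r$. If $\theta$ is attached to $h\in SL(2,\Z)$, then $\theta\circ\iota=\iota\circ h$.
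\end{theorem}

\begin{proof}
By Propositions~\ref{loops} and~\ref{mac} and Lemma~\ref{pi}, we have $\pi(L_u)=E_u$ for $u=(\pm1,0),(0,\pm1)$. As $\pi$ is faithful, this defines $\iota$. By Proposition~\ref{loops}, the restriction of $\theta$ to $\iota(\SH)$ depends only on $h$. So it suffices to check equivariance for $S$ and $\sigma_+$.

For $S$ it holds on the four generators. Conjugation by $\mathsf T$ fixes the $H_r$. It sends $Y_{x_1}$ to $Y_{x_1+p_1}=[Y_{x_1},H_1]/(q-q^{-1})$, in agreement with $\gamma\check H\gamma^{-1}=[\check H,e_1]/(q-q^{-1})$. The same holds for $Y_{-x_n}$ by symmetry. By Step 3 above, the four elements $L_u$ lie in the algebra generated by these elements and $H_n^{-1}$. This proves equivariance for $\sigma_+$.
\end{proof}

\section{Ruijsenaars wavefunctions as matrix coefficients}\label{sec5}

For an operator $I$ on $L^2(\R^n)$, the matrix coefficient $\ha{\Psi_\la,I\Psi_\mu}$ is by definition the kernel of $\Wc I\Wc^*$ with respect to $m(\mu)d\mu$.

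\begin{theorem}\label{main}
Let $n\ge2$, $b>0$ and $\tau\in\R$.
\begin{enumerate}
\item Up to a phase, the operator attached to $h\in SL(2,\Z)$ does not depend on the chosen path.
\item The phases can be chosen so that these operators form a unitary representation $h\mapsto I_h$ of $SL(2,\Z)$ on $L^2(\R^n)$, in which
$$
\Wc I_S\Wc^*=\Fc,\qquad I_{\sigma_+}=C_n^{-1/3}\,\mathsf T,\qquad (I_S^2f)(x)=f(x^*).
$$
Here $C_n$ is given by \eqref{Cn}, and any cube root may be used.
\end{enumerate}
In particular $\Phi^\tau_\mu(\la)=\ha{\Psi_\la,I_S\Psi_\mu}$, and \eqref{gauss} holds.
\end{theorem}

\subsection{The operator attached to $S$}
The following lemma is proved by the perturbation argument of \cite{BCP}.

\begin{lemma}\label{esa}
For small $b$, each $H_r$ is essentially self-adjoint on $\Dc$.
\end{lemma}

\begin{proof}
The operator $H_r$ is a sum of positive operators $Y_w$. For small $b$, any two of its exponents satisfy $\Re q^{(w,w')}\ge0$. We show by induction that such a sum is self-adjoint on the intersection of the domains of its terms. Lemma~\ref{domain}(1) then finishes the proof.

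Let $A$ be such a sum, let $B=Y_{w'}$ be one more term, and put $B_\epsilon=(\epsilon+B^{-1})^{-1}$ for $\epsilon>0$. For a term $Y_w$ of $A$ and $f$ in its domain,
$$
\Re\ha{Y_wf,B_\epsilon f}=\Re\big\langle Y_{w/2}f,(\epsilon+q^{(w,w')}B^{-1})^{-1}Y_{w/2}f\big\rangle\ge0.
$$
Given $\phi\in L^2$, solve $(1+A+B_\epsilon)f_\epsilon=\phi$. Pairing with $B_\epsilon f_\epsilon$ gives $\|B_\epsilon f_\epsilon\|\le\|\phi\|$. So $f_\epsilon$, $Af_\epsilon$ and $B_\epsilon f_\epsilon$ are bounded. A weak limit point $f$ as $\epsilon\to0$ lies in the domains of $A$ and $B$, and satisfies $(1+A+B)f=\phi$. Thus $1+A+B$ is onto, and $A+B$ is self-adjoint.
\end{proof}

\begin{prop}\label{ident}
If $I$ is attached to $S$, then $\Wc I\Wc^*$ is a scalar multiple of $\Fc$.
\end{prop}

\begin{proof}
First let $b$ be small and let the numbers $\kappa,z$ be algebraically independent, so that $\Bbbk\subset\mathbb C$. The required bound on $b$ will depend only on $n$ and the path.

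The element $\iota(M_r)$ is a noncommutative polynomial in the $H_j$, $H_n^{-1}$, $Y_{x_1}$ and $Y_{-x_n}$. By Theorem~\ref{whit} and Lemmas~\ref{West} and~\ref{pi}, we get $\Wc\iota(M_r)f=M_r\Wc f$ for $f\in\Dc$.

Let $a_J$ be the coefficient of $\prod_{j\in J}T_j$ in $m(\la)M_r$. It is an entire function, of exponential growth in strips. On real $\la$, the shift $\la_j\mapsto\la_j-ib$, $j\in J$, turns $a_J$ into $\overline{a_J}$. We may therefore shift contours in $\int\overline{\Phi_\mu}\,(M_r\Wc f)\,m\,d\la$, using Theorem~\ref{known}(1) and Lemma~\ref{West}(2). By Theorem~\ref{known}(2), the result is
$$
\Fc^*M_r\Wc f=e_r(\La)\Fc^*\Wc f.
$$
So the self-adjoint operator $\widehat M_r=\Wc^*\Fc e_r(\La)\Fc^*\Wc$ agrees with $\iota(M_r)$ on $\Dc$. By Lemma~\ref{domain}(1), they also agree on $\Ec_1$.

By Theorem~\ref{daha} and Lemma~\ref{domain}(2), $IH_rf=\widehat M_rIf$ for $f\in\Dc$. Thus $I^{-1}\widehat M_rI$ and $\Wc^*e_r(\La)\Wc$ are both self-adjoint extensions of $H_r|_\Dc$. They coincide by Lemma~\ref{esa}. Hence $\Fc^*\Wc I\Wc^*$ commutes with the spectral projections of all the $e_r(\La)$. These functions separate the orbits of the symmetric group on $\R^n$, so
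$$
\Wc I\Wc^*=\Fc\,a
$$
for some unimodular multiplication operator $a$.

The operator $\Wc^*\Pi\Wc I^{-1}$ also induces $S=(-1)S^{-1}$ on $\SH$, and the same argument applies to it. We get $\Pi a^{-1}\Fc^{-1}=\Fc a'$ for another unimodular function $a'$. Since $\Fc^{-1}=\Pi\Fc$, this says that
$$
a(-\la)^{-1}\Phi_\mu(\la)=\Phi_\mu(\la)\,a'(\mu)
$$
almost everywhere. The kernel $\Phi$ is real analytic in each of $\la$ and $\mu$ and is not identically zero, so it is nonzero almost everywhere. Hence $a$ is constant.

To remove the restrictions on the parameters, consider for $f_1,f_2\in\Dc$ the two forms
$$
\ha{f_1,If_2}\qquad\text{and}\qquad\ha{\Wc f_1,\Fc\Wc f_2}.
$$
Choose the phase of $\widehat\vartheta$ continuously in $\tau$ and independently of $b$. Both forms are then continuous in $(b,\tau)$ and real analytic in $b>0$. For the first this holds because $\varphi|_\R$ is holomorphic in $b$ and locally uniformly bounded. For the second it follows from \eqref{Phibound} and Lemma~\ref{West}(1).

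Proportionality of two nonzero forms is the vanishing of all $2\times2$ minors of their values. We have proved it on a dense subset of $(0,b_0)\times\R$. It holds on that whole set by continuity, and for all $b>0$ by analyticity.
\end{proof}

Let $I_0$ be attached to the identity, and let $I$ be attached to $S$. Then $I_0I$ is also attached to $S$, so $I_0$ is a scalar by Proposition~\ref{ident}. This proves Theorem~\ref{main}(1), and shows that our operators form a projective representation. In particular
\begin{equation}\label{proj}
(\Fc\gamma)^3=C_n'\,\Pi
\end{equation}
for some constant $C_n'$. For $n=1$, the Fresnel integral gives \eqref{proj} with $C_1'=e^{\pi i/4}$.

\subsection{The phase}

\begin{prop}\label{phase}
For $n\ge2$ one has $C'_n=C'_{n-1}C'_1\,\varrho$, where $\varrho=e^{\pi i(n-1)gg^*/2}$.
\end{prop}

\begin{proof}
Write $\Fc_n$ for the transform in $n$ variables, and $\Fc=\Fc_{n-1}$. Let $\Gc\subset\Hc_{n-1}$ be the span of the products of a Gaussian in $\ul\la$ with a compactly supported continuous symmetric function of the differences $\la_j-\la_k$. This space is dense and stable under $\gamma$. By \eqref{HR},
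\begin{equation}\label{shift}
\Phi_\mu(\la+(s,\dots,s))=e^{-2\pi is\ul\mu}\Phi_\mu(\la),
\end{equation}
and likewise with $\la$ and $\mu$ interchanged. So $\Fc$ is the tensor product of a Fourier transform in $\ul\la$ with a unitary operator in the differences. In particular, the elements of $\Fc^{\pm1}\Gc$ are finite sums of Gaussians in $\ul\la$ times square integrable functions of the differences.

\emph{Step 1: one distant particle.} Let $\mathsf K_s$ and $\widehat{\mathsf K}_s$ be multiplication by $\prod_kK_g(s-\la_k)$ and $\prod_kK_{g^*}(s-\la_k)$ on $\Hc_{n-1}$. As observed in \cite{BDKK}, formula \eqref{HR} can be written
$$
\Phi_\mu(\la)=e^{-2\pi i\la_n\mu_n}\big(\Qc(\mu_n)\mathsf K_{\la_n}\Phi_{\mu'}\big)(\la').
$$
By \eqref{Kbound}, the kernel of $\Qc(s)$ lies in $\Hc_{n-1}$ as a function of $\nu$, with norm at most exponential in $\la'$. So $\phi\mapsto\ha{f',\Qc(s)\phi}$ is a bounded functional for $f'\in\Gc$. By Theorem~\ref{known}(3), it equals $\langle f',\Fc\widehat{\mathsf K}_s\Fc^{-1}\phi\rangle$ on $\Fc\Gc$, and hence everywhere. For $f,f'\in\Gc$ we conclude that
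$$
\iint\overline{f'(\la')}\,\Phi_\mu(\la)f(\mu')\,m(\la')m(\mu')\,d\la'd\mu'=e^{-2\pi i\la_n\mu_n}\big\langle f',\Fc\widehat{\mathsf K}_{\mu_n}\Fc^{-1}\mathsf K_{\la_n}\Fc f\big\rangle.
$$

Fix signs $\epsilon,\epsilon'$, and multiply the last inner product by $e^{\pi(n-1)(\epsilon'g\la_n+\epsilon g^*\mu_n)}$. By \eqref{Kbound} the result is bounded in $(\la_n,\mu_n)$. As $\epsilon'\la_n$ and $\epsilon\mu_n$ tend to $+\infty$, dominated convergence gives the limit
\begin{equation}\label{lim}
\big\langle f',\Fc e^{\epsilon\pi g^*\ul\la}\Fc^{-1}e^{\epsilon'\pi g\ul\la}\Fc f\big\rangle=\varrho^{\epsilon\epsilon'}\big\langle e^{\epsilon'\pi g^*\ul\la}f',\ \Fc e^{\epsilon\pi g^*\ul\la}f\big\rangle.
\end{equation}
The equality holds because, by \eqref{shift}, $\Fc e^{\epsilon\pi g^*\ul\la}\Fc^{-1}$ shifts all $n-1$ variables by $i\epsilon g^*/2$.

\emph{Step 2: wave packets.} Let $\chi$ be a unit Gaussian on $\R$ whose modulus has fixed shape and is centred at $aR$. Here $a\ne0$ has sign $\epsilon$, and $R\to+\infty$. For $f\in\Gc$, define $J(f,\chi)\in\Hc_n$ as the sum of
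$$
f(\la')\,\chi(\la_n)\prod_{k<n}e^{-\epsilon\pi g(\la_n-\la_k)}
$$
over the $n$ choices of the variable playing the role of $\la_n$. Then
$$
\gamma J(f,\chi)=J(\gamma f,\gamma\chi),\qquad \Pi J(f,\chi)=J(\Pi f,\Pi\chi).
$$
With $s_k=\epsilon(\la_n-\la_k)$ we have
$$
m(\la)=\frac{m(\la')}n\prod_{k<n}e^{\pi(g+g^*)s_k}\big(1-e^{-2\pi bs_k}\big)\big(1-e^{-2\pi s_k/b}\big).
$$
The $n$ summands of $J$ concentrate on disjoint regions, so $\|J(f,\chi)\|\to\|f\|$.

Suppose that $\Fc_1\chi$ is centred at $a'R$, where $a'\ne0$ has sign $\epsilon'$. Expand the brackets in $m(\la)$ and $m(\mu)$. Every correction term replaces $f$ or $f'$ by an element of $\Gc$ and carries a factor exponentially small in $\epsilon\mu_n$ or $\epsilon'\la_n$. By the boundedness in Step 1, these terms tend to zero. The main term is computed by \eqref{lim}:
$$
\ha{J(f',\Fc_1\chi),\,\Fc_nJ(f,\chi)}\longrightarrow\varrho^{\epsilon\epsilon'}\ha{f',\Fc f}.
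$$
By unitarity,
\begin{equation}\label{approx}
\big\|\Fc_nJ(f,\chi)-\varrho^{\epsilon\epsilon'}J(f',\Fc_1\chi)\big\|\longrightarrow\|\Fc f-f'\|.
\end{equation}

Take $\chi(s)=2^{1/4}e^{-\pi(s-R)^2+2\pi iRs}$. For $k=0,1,2,3$, the packets $(\Fc_1\gamma)^k\chi$ are centred at $R,2R,R,-R$. The successive values of $\epsilon\epsilon'$ are thus $1,1,-1$. Apply \eqref{approx} three times, choosing $f'\in\Gc$ each time so that the right side is arbitrarily small. We obtain
$$
\big\|(\Fc_n\gamma)^3J(f,\chi)-\varrho\,C'_{n-1}C'_1\,\Pi J(f,\chi)\big\|\longrightarrow0.
$$
Comparison with \eqref{proj} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Since $gg^*=4\tau^2-c_b^2$, Proposition~\ref{phase} gives $C_n'=C_n$. Put $I_S=\Wc^*\Fc\Wc$ and $I_{\sigma_+}=C_n^{-1/3}\mathsf T$. By \eqref{proj} and $\Fc^2=\Pi$, these operators satisfy the defining relations $S^4=1$ and $(S\sigma_+)^3=S^2$ of $SL(2,\Z)$.

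The operator $I_{\sigma_+}$ is attached to $\sigma_+$, and $I_S$ is attached to $S$ by Proposition~\ref{ident}. Hence every $I_h$ is attached to $h$. The formula for $I_S^2$ follows from $\Psi_\la(x^*)=\Psi_{-\la}(x)$. Finally, \eqref{proj} is equivalent to $\Fc\gamma\Fc=C_n\gamma^{-1}\Fc\gamma^{-1}$, which is \eqref{gauss}.
\end{proof}

For $n=2$ one can take $C_2^{1/3}=e^{\pi i(1-c_b^2)/6}e^{2\pi i\tau^2/3}$. This is the phase used in \cite[Section 4.2]{DKKSS}.

\appendix
\section{Quantum dilogarithms}

We use the following standard facts, for which see \cite{SS18,BDKK}. For $\Re b>0$ and $|\Im s|<\Re\omega$, the quantum dilogarithm is
$$
\varphi(s)=\exp\Big(\frac14\int_{\R+i0}\frac{e^{-2is\xi}}{\sh(b\xi)\sh(b^{-1}\xi)}\frac{d\xi}\xi\Big).
$$
It is holomorphic in $(s,b)$ and nonzero there. It extends meromorphically in $s$ and satisfies
\begin{equation}\label{func}
\varphi(s-ib/2)=(1+e^{2\pi bs})\,\varphi(s+ib/2).
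\end{equation}
For real $b$ one has $\overline{\varphi(s)}\varphi(\bar s)=1$. In horizontal strips, locally uniformly in $b$, we have $\varphi(s)\to1$ as $\Re s\to-\infty$ and $\varphi(s)\sim\varphi(0)^2e^{\pi is^2}$ as $\Re s\to+\infty$. In particular $\varphi^{\pm1}$ is bounded on $\R$, also for complex $b$.

The double sine function with periods $b,b^{-1}$, and the kernel function, are given by
$$
S_2(\omega-is)=e^{-\pi is^2/2}\frac{\varphi(s)}{\varphi(0)},\qquad K_g(s)=\frac1{S_2(g^*/2+is)\,S_2(g^*/2-is)}.
$$
The function $K_{g^*}$ is obtained by interchanging $g$ and $g^*$. For real arguments, the asymptotics of $\varphi$ show that $K_g(s)e^{\pi g|s|}$ is bounded, and
\begin{equation}\label{Kbound}
\lim_{|s|\to\infty}K_g(s)e^{\pi g|s|}=1,\qquad|\eta(\nu)m(\nu)|\le C\exp\Big(2\pi\Re g\sum_{j<k}|\nu_j-\nu_k|\Big).
\end{equation}
The bounds are locally uniform for $(b,\tau)$ near $\R_{>0}\times\R$.

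\end{document}
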